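\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\title[Area and Compactness of CMC Surfaces]{Area and Compactness of Constant Mean Curvature Surfaces in the Three Sphere without Mean Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that a closed embedded surface of genus $g\geq1$ and constant mean curvature $H$ in the round three sphere has area between $c/(1+H)$ and $Cg/(1+H)$. It lies within distance $C/H$ of at most $\max\{1,3g-3\}$ great circles and $C(g-1)$ points. As an application, we obtain a compactness theorem that assumes only a genus bound. We also show that positive curvature is not enough for this: there are smooth metrics, arbitrarily close to the round one, which contain embedded constant mean curvature tori of unbounded area.
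\end{abstract}

\maketitle

\section{Introduction}
Let $\mb S^3\subset\mb R^4$ be the unit sphere. By a CMC surface we mean a closed connected surface of constant mean curvature $H$. Here $H$ is the average of the principal curvatures, and the normal is chosen so that $H\geq0$. An embedded CMC surface in $\mb S^3$ of genus $0$ is a round sphere, by the theorem of Hopf and Chern. One of genus $1$ is rotational, by Brendle \cite{Br1} and Andrews-Li \cite{AL}. In higher genus no classification is known, and the basic question is whether the genus alone controls the surface.

In this paper we show that it does. We write $|\Sigma|$ for the area of $\Sigma$, and $c,C$ for positive universal constants.

\begin{theorem}\label{T:area}
Let $\Sigma\subset\mb S^3$ be an embedded CMC surface of genus $g\geq1$ and mean curvature $H$. Then
\begin{equation}\label{E:main}
\frac{c}{1+H}\leq|\Sigma|\leq\frac{Cg}{1+H}.
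\end{equation}
Moreover, $|\Sigma|\leq C\sqrt g$ whenever $H\geq1$.
\end{theorem}

So for each genus the order of the area in $H$ is determined exactly. The upper bound comes from the following description of the surface.

\begin{theorem}\label{T:circles}
Let $\Sigma\subset\mb S^3$ be an embedded CMC surface of genus $g\geq1$ with $H>0$, and let $\Omega$ be its mean convex side. Then $\overline\Omega$ lies within distance $C/H$ of the union of
\begin{enumerate}
\item at most $\max\{1,3g-3\}$ great circles, and
\item at most $C(g-1)$ points.
\end{enumerate}
\end{theorem}

\subsection{Compactness Theorem}
For embedded minimal surfaces in a three manifold with positive Ricci curvature, Choi-Wang \cite{CW} bounded the area by the genus, and Choi-Schoen \cite{CS} deduced compactness. In \cite{Su} Sun extended compactness to CMC surfaces under three hypotheses: bounds on the genus, on the area and on $H$. His Remark 6.5 points to the problem of removing the area bound. Meeks-Tinaglia \cite{MT} proved area bounds in flat tori, for $H$ in a compact subset of $(0,\infty)$. To our knowledge, no area bound in $\mb S^3$ independent of $H$ was known for any $g\geq2$.

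Our estimates remove two of the three hypotheses in $\mb S^3$.

\begin{theorem}\label{T:compactness}
Let $\Sigma_i\subset\mb S^3$ be embedded CMC surfaces of a fixed genus $g\geq1$, with mean curvatures $H_i$. After passing to a subsequence,
\begin{enumerate}
\item either: $H_i$ and $|\Sigma_i|$ are bounded, so that the compactness theorem of \cite{Su} applies;
\item or: $H_i\to\infty$, $|\Sigma_i|\to0$, and $\Sigma_i$ converges in Hausdorff distance to a balanced geodesic network contained in at most $\max\{1,3g-3\}$ great circles.
\end{enumerate}
\end{theorem}

Here a {\bf geodesic network} is a connected finite union of geodesic arcs. We call it {\bf balanced} if, at each of its points, $0$ lies in the convex hull of the directions of the outgoing arcs. In particular it has no free ends and no corners.

The proof has two main ingredients. The first is a quantitative form of the theorem of Brendle and Andrews-Li. Let $\mu(x)$ be the curvature of the largest ball in $\Omega$ touching $\Sigma$ at $x$, and let $\lambda_1$ be the larger principal curvature. Using the two-point function of Andrews \cite{An}, they showed that $\mu=\lambda_1$ on tori. We show that in any genus the failure of this equality is bounded by $g-1$. For example,
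\begin{equation}\label{E:QPS}
H\int_\Sigma(\mu-\lambda_1)\leq4\pi(g-1).
\end{equation}
Integral estimates for $\mu$, based on its semiconvexity, go back to Brendle's work on mean curvature flow \cite{Br2}. Recently Niu \cite{Ni} used the inscribed radius to study do Carmo's question for properly embedded hypersurfaces.

The second ingredient is the flux of Korevaar-Kusner-Solomon \cite{KKS}. Outside $C(g-1)$ small balls, every point of $\Sigma$ is close to a short loop with nonzero flux, and the axis of this flux is a great circle passing nearby. The flux is a homological invariant, so only boundedly many axes occur. This makes Theorem \ref{T:circles} a compact counterpart of the structure theorem of Korevaar-Kusner \cite{KK} in $\mb R^3$, though the proof is different. Counting disjoint loops by the genus is also a step in \cite{MT}.

\subsection{Condensation Phenomenon}
Mazzeo-Pacard \cite{MP} constructed CMC tubes with $H\to\infty$ around nondegenerate closed geodesics. The question of which sets can arise as limits is raised in \cite{MMP} and \cite{Bu}. In a general manifold the limit can have free ends \cite{BM}, or consist of curves that are not geodesics \cite{Bu}. Theorem \ref{T:compactness} excludes both in $\mb S^3$ when the genus is bounded, with no assumption on the second fundamental form.

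The Choi-Wang bound holds for every metric with positive Ricci curvature, so one may expect the same of an area bound independent of $H$. This is false.

\begin{theorem}\label{T:example}
Every $C^\infty$ neighbourhood of the round metric on $\mb S^3$ contains a smooth metric with the following property. There is a sequence of pairwise non-isotopic embedded CMC tori whose areas and mean curvatures tend to infinity.
\end{theorem}

Thus in general positive curvature, the bounds on area and on $H$ in \cite{Su} cannot both be dropped. We leave two things open. We do not determine the optimal dependence on $g$ in \eqref{E:main}, and we prove no area estimate for non-round metrics.

\subsection{Organization of the Paper}
In section 2 we prove the integral estimates for inscribed balls. In section 3 we study the flux and prove Theorem \ref{T:circles}. In section 4 we prove Theorems \ref{T:area} and \ref{T:compactness}. In section 5 we construct the examples. The second derivatives of the two-point function are computed in the appendix.

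\section{Inscribed Ball Estimate}
In this section $\Sigma\subset\mb S^3$ is an embedded CMC surface of genus $g\geq1$. Let $\nu$ be its unit normal, $\Omega$ the side into which $\nu$ points, and $A=-\nabla\nu$. The principal curvatures and the Gauss curvature are
\[\lambda_1=H+\kappa,\qquad\lambda_2=H-\kappa,\qquad K=1+H^2-\kappa^2,\]
where $\kappa\geq0$. By the Gauss-Bonnet theorem,
\begin{equation}\label{E:GB}
\int_\Sigma\kappa^2=(1+H^2)|\Sigma|+4\pi(g-1).
\end{equation}
The Hopf differential is holomorphic and nonzero. Hence the umbilic points $\{\kappa=0\}$ are finite in number, and away from them
\begin{equation}\label{E:Hopf}
\Delta\log\kappa=2K.
\end{equation}

\subsection{Tools for the Estimate}
Define
\[\mu(x)=\sup_{y\in\Sigma\setminus\{x\}}\frac{\langle y,\nu(x)\rangle}{1-\langle x,y\rangle}=\sup_{y\in\Sigma\setminus\{x\}}\frac{2\langle y-x,\nu(x)\rangle}{|y-x|^2}.\]
Then $\mu=\cot\rho$, where $\rho(x)$ is the radius of the largest geodesic ball in $\Omega$ touching $\Sigma$ at $x$. As $y\to x$ in a direction $e$, the quotient tends to $A(e,e)$. So $\mu$ is continuous and $\mu\geq\lambda_1$. Put
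\[m=\mu-H\geq\kappa.\]
If $m(x)=0$, a sphere of mean curvature $H$ touches $\Sigma$ from inside, and the maximum principle gives $g=0$. Therefore $m>0$ everywhere. In particular $\rho<\pi/2$, and when $H>0$,
\begin{equation}\label{E:inradius}
\dist(z,\Sigma)\leq\max\rho\leq1/H\quad\text{for all }z\in\Omega.
\end{equation}

The open set $U=\{m>\kappa\}$ contains the umbilic points. On $U$ the supremum is attained at points $y$ that stay away from $x$, locally uniformly. So there $\mu$ is locally the supremum of a family of functions bounded in $C^2$, and is locally semiconvex. Consequently $\mu$ is locally Lipschitz on $U$ and twice differentiable almost everywhere, and its distributional Hessian is at least its pointwise Hessian. On $U$ we set
\[W=\mu I-A,\qquad D=\det W=m^2-\kappa^2,\qquad\zeta=W^{-1}\nabla\mu,\qquad X=\frac Dm W^{-1}\zeta.\]
The eigenvalues of $W$ are $m\mp\kappa\in(0,2m)$. In particular $|X|\leq2|\zeta|$.

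\begin{lemma}\label{L:PDE}
In the sense of distributions on $U$,
\begin{align}
\Delta\log m&\geq2K+\frac{2HD}{m},\label{E:first}\\
\dv X&\geq\frac{2D}{m^2}(1+H^2)+\kappa^2+|\zeta|^2.\label{E:second}
\end{align}
\end{lemma}

We prove this in the appendix. The first inequality is a weak form of \cite[Proposition 3 and its corollary]{AL}, that is, of their key two-point computation. The second comes from a different trace of the same Hessian. It is an inequality of Jacobi type, and it remains useful when $H=0$.

\begin{lemma}\label{L:volume}
$\displaystyle\int_\Sigma\frac1{1+\mu}\leq3\Vol(\Omega)$.
\end{lemma}

\begin{proof}
For $0<r<\rho(x)$, the point $x\cos r+\nu(x)\sin r$ lies in $\Omega$ and has $x$ as its unique nearest point on $\Sigma$. So these points are all distinct. The Jacobian of this parametrization is
\[\prod_{j=1}^2(\cos r-\lambda_j\sin r)\geq(\cos r-\mu\sin r)^2=\frac{\sin^2(\rho-r)}{\sin^2\rho}\geq\Big(1-\frac r\rho\Big)^2.\]
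Hence $\Vol(\Omega)\geq\frac13\int_\Sigma\rho$. Finally $\rho\geq\sin\rho\geq(1+\mu)^{-1}$.
\end{proof}

\subsection{Brendle-Andrews-Li Type Estimate}
For $t>0$ let
\[E_t=\{x\in\Sigma:m(x)\geq e^t\kappa(x)\}.\]

\begin{theorem}\label{T:defect}
Inequality \eqref{E:QPS} holds, and for $0<t\leq2$,
\begin{equation}\label{E:defect}
\int_{E_t}(1+H^2+\kappa^2)\leq\frac{128\pi(g-1)}{t^2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $f=2HD/m$, which is continuous, nonnegative, and zero outside $U$. We claim that the distribution
\[\omega=\Delta\log m-2K\]
satisfies $\omega\geq f$ on all of $\Sigma$. On $U$ this is \eqref{E:first}. Away from the umbilic points put $v=\log(m/\kappa)\geq0$, so that $\omega=\Delta v$ by \eqref{E:Hopf}. If $\chi$ is smooth, convex and zero near $(-\infty,0]$, then $\chi(v)$ is supported in $U$, and $\Delta\chi(v)\geq\chi'(v)f$. Letting $\chi(v)\to v$ gives $\Delta v\geq f$. This proves the claim.

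Thus $\omega$ is a nonnegative measure, with total mass
\begin{equation}\label{E:mass}
\omega(\Sigma)=-2\int_\Sigma K=8\pi(g-1).
\end{equation}
Since $D/m\geq m-\kappa=\mu-\lambda_1$, we get \eqref{E:QPS}.

Next let $\tau=t/2\leq1$ and $\psi=\min\{1,(v-\tau)_+/\tau\}$, where $v=+\infty$ at the umbilic points. Then $\psi$ is Lipschitz, has compact support in $U$, and equals $1$ on $E_t$. The function $1-\psi$ vanishes near the umbilic points, and away from them $v$ is a continuous subharmonic function, hence in $W^{1,2}_{\rm loc}$. So \eqref{E:mass} gives
\[\int_\Sigma|\nabla\psi|^2=\frac1\tau\int_\Sigma\langle\nabla\psi,\nabla v\rangle=\frac1\tau\int_\Sigma(1-\psi)\,d\omega\leq\frac{8\pi(g-1)}\tau.\]
On the support of $\psi$ we have $2D/m^2\geq2(1-e^{-2\tau})\geq\tau$. Testing \eqref{E:second} with $\psi^2$, we obtain
\[\tau\int_\Sigma\psi^2(1+H^2+\kappa^2)+\int_\Sigma\psi^2|\zeta|^2\leq4\int_\Sigma\psi|\nabla\psi||\zeta|\leq\int_\Sigma\psi^2|\zeta|^2+4\int_\Sigma|\nabla\psi|^2.\]
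These two estimates give \eqref{E:defect}.
\end{proof}

\section{Flux and Great Circles}
In this section we prove Theorem \ref{T:circles}.

\subsection{The Axis of a Loop}
Orient $\Sigma$ so that $(x,\nu,e_1,e_2)$ is a positive basis of $\mb R^4$ for each positive orthonormal frame $e_1,e_2$. Let $J$ be the rotation with $Je_1=e_2$, and let $\star$ be the Hodge star on $\Lambda^2\mb R^4$. Consider the $\Lambda^2\mb R^4$-valued one-form
\[\alpha=x\wedge J\,dx+H\star(x\wedge dx).\]
It is closed, because
\[d\alpha(e_1,e_2)=-2H\,x\wedge\nu+2H\star(e_1\wedge e_2)=0.\]
So the {\bf flux} $F(\gamma)=\int_\gamma\alpha$ of a loop depends only on its homology class.

Any nonzero $F\in\Lambda^2\mb R^4$ can be written as $a\,\epsilon_1\wedge\epsilon_2+b\,\epsilon_3\wedge\epsilon_4$ in some orthonormal basis, with $|a|\geq|b|$. We fix one such basis for each pair $\pm F$. The great circle $\mathcal C_F$ in the plane of $\epsilon_1,\epsilon_2$ is the {\bf axis} of $F$. For $p\in\mb S^3$,
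\[|p\wedge F|^2=a^2(p_3^2+p_4^2)+b^2(p_1^2+p_2^2)\geq\tfrac12|F|^2\sin^2\dist(p,\mathcal C_F).\]
Hence
\begin{equation}\label{E:axis}
\dist(p,\mathcal C_F)\leq3\,\frac{|p\wedge F|}{|F|}.
\end{equation}

\subsection{Existence of Short Loops}
We write $B^\Sigma_r(x)$ for the open intrinsic ball.

\begin{lemma}\label{L:loop}
There is a universal $L\geq1$ with the following property. Suppose $\Sigma$ is an embedded CMC surface of positive genus with $H\geq L$, and $x\in\Sigma$ satisfies
\begin{equation}\label{E:good}
\int_{E_{1/L}\cap B^\Sigma_{L/H}(x)}(H^2+\kappa^2)\leq\frac1L.
\end{equation}
Then $B^\Sigma_{L/H}(x)$ contains a simple closed curve whose flux $F$ is nonzero and satisfies $\dist(x,\mathcal C_F)\leq L/H$.
\end{lemma}

\begin{proof}
We argue by contradiction. Let $(\Sigma_i,x_i)$, with mean curvature $H_i\geq i$, be a counterexample for $L=i$. We pass to subsequences freely, and constants in this proof may depend on the sequence but not on $i$.

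\emph{Step 1: blow-up.} If $\kappa/H_i$ is uniformly bounded on $B^{\Sigma_i}_{R/H_i}(x_i)$ for every $R$, put $p_i=x_i$ and $\Lambda_i=H_i$. Otherwise its supremum tends to infinity for some $R$. In that case let $p_i$ maximize
\[\kappa(y)\Big(\frac{R+1}{H_i}-\dist_{\Sigma_i}(x_i,y)\Big),\]
and put $\Lambda_i=\kappa(p_i)$. Then $\Lambda_i/H_i\to\infty$, and $\kappa\leq2\Lambda_i$ on intrinsic balls about $p_i$ whose radii, multiplied by $\Lambda_i$, tend to infinity. In both cases $\Lambda_i\geq H_i$ and $\dist_{\Sigma_i}(x_i,p_i)\leq C/H_i$.

Rotate so that $p_i=p$ is fixed, and rescale by $z=\Lambda_i(x-p)$. The rescaled surfaces have locally bounded second fundamental form in the intrinsic sense. By elliptic estimates they converge smoothly, as pointed immersions, to a complete connected immersion
\[z:S\to p^\perp=\mb R^3\]
with constant mean curvature $\hat H\in\{0,1\}$. Thus each compact domain of $S$ is embedded in $\Sigma_i$, for large $i$, by a map $\varphi_i$ along which the rescaled immersions converge. We mark the curvatures of $S$ with a hat.

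The limit is not totally umbilic. In the second case $\hat\kappa=1$ at the base point. In the first case a totally umbilic limit would be a round sphere, and then $\Sigma_i$ would have genus $0$.

Since $E_t\subset E_{1/i}$ for large $i$, and \eqref{E:good} is scale invariant, we have:
\begin{itemize}
\item[$(*)$] there are no $c_0>0$ and nonempty open set $V\Subset\{\hat\kappa>0\}$ such that $\mu\geq\lambda_1+c_0\Lambda_i$ on $\varphi_i(V)$ for infinitely many $i$.
\end{itemize}

\emph{Step 2: the limit is foliated by circles.} Let $e_1,e_2=Je_1$ be the principal directions on $\{\hat\kappa>0\}$. Along the geodesic $q(r)$ starting at $q$ in the direction $e_1$,
\[\langle z(q(r))-z(q),\nu(q)\rangle-\frac{\hat\lambda_1(q)}2|z(q(r))-z(q)|^2=\frac{e_1\hat\kappa(q)}6\,r^3+O(r^4).\]
If $e_1\hat\kappa(q)\neq0$, this is positive for some small $r$. The strict inequality persists for points near $q$ and passes to $\Sigma_i$. By the definition of $\mu$, this contradicts $(*)$. So $e_1\hat\kappa=0$.

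Put $k=\langle\nabla_{e_1}e_1,e_2\rangle$. The Codazzi equations now give $\nabla_{e_2}e_1=0$ and $e_2\hat\kappa=2k\hat\kappa$. Then $[e_1,e_2]=-ke_1$, so $e_1e_2\hat\kappa=0$, and hence $e_1k=0$.

Let $\gamma$ be an integral curve of $e_1$. It is defined for all time, since $\hat\kappa$ is a positive constant on it. Along $\gamma$ we have the constant coefficient system
\[e_1'=ke_2+\hat\lambda_1\nu,\qquad e_2'=-ke_1,\qquad\nu'=-\hat\lambda_1e_1.\]
Therefore $z\circ\gamma$ is a circle of radius $r=(k^2+\hat\lambda_1^2)^{-1/2}$, and the frame has period $2\pi r$.

\emph{Step 3: the curve closes up.} Suppose $\gamma(0)\neq\gamma(2\pi r)$ in $S$. These two points have the same image and the same normal. Small disjoint neighbourhoods of them correspond to two disjoint graphs in $\Sigma_i$ over a common disk. The graphs are ordered, so their limits are ordered and touch. By the maximum principle the limits coincide.

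So the rescaled distance between the two graphs tends to zero. One of them lies on the side of the other into which $\nu$ points. On the latter graph $\Lambda_i\rho\to0$, that is, $\mu/\Lambda_i\to\infty$. This contradicts $(*)$. Hence $\gamma$ is a simple closed curve in $S$, and $\gamma_i=\varphi_i(\gamma)$ is a simple closed curve in $\Sigma_i$ at intrinsic distance at most $C/H_i$ from $x_i$.

\emph{Step 4: the flux.} Define the cross product on $p^\perp$ by $\star(a\wedge b)=p\wedge(a\times b)$. On $S$ we then have $e_1\times e_2=\nu$. Substitute $x=p+z/\Lambda_i$ in $\alpha$, and use $\int_{\gamma_i}dz=0$ and $\langle z,p\rangle=-|z|^2/(2\Lambda_i)$. We get
\begin{equation}\label{E:fluxlimit}
\Lambda_iF(\gamma_i)=p\wedge f_i+O(\Lambda_i^{-1}),\qquad f_i\to f=\int_\gamma(\nu+\hat Hz)\times dz.
\end{equation}
The vector $f$ is unchanged by translations, so we may measure $z$ from the center of the circle. Then $z=-r^2(ke_2+\hat\lambda_1\nu)$. The unit vector $b=r(\hat\lambda_1e_2-k\nu)$ is constant along $\gamma$, and
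\[(\nu+\hat Hz)\times e_1=e_2-\hat Hrb.\]
Thus
\[\langle f,b\rangle=2\pi r^2(\hat\lambda_1-\hat H)=2\pi r^2\hat\kappa>0.\]
By \eqref{E:fluxlimit}, the flux $F_i=F(\gamma_i)$ is nonzero for large $i$, and $|p\wedge F_i|\leq C|F_i|/\Lambda_i$. By \eqref{E:axis}, $\dist(x_i,\mathcal C_{F_i})\leq C/H_i$. So the conclusion of the lemma holds for large $i$, a contradiction.
\end{proof}

\subsection{Counting the Axes}
\begin{proof}[Proof of Theorem \ref{T:circles}]
We prove the theorem with distance $4L/H$. If $H<L$ this exceeds $\pi$, and there is nothing to prove. Otherwise choose a maximal set $\{x_j\}\subset\Sigma$ with mutual distances at least $2L/H$ in $\mb S^3$. The balls $B^\Sigma_{L/H}(x_j)$ are disjoint. By \eqref{E:defect}, condition \eqref{E:good} fails for at most $128\pi L^3(g-1)$ of the $x_j$. These are the exceptional points.

For each remaining $x_j$, Lemma \ref{L:loop} gives a simple closed curve $\gamma_j$. These curves are disjoint. They are essential, because their fluxes are nonzero. On a surface of genus $g$, disjoint essential simple closed curves fall into at most $\max\{1,3g-3\}$ isotopy classes. Isotopic curves have the same flux up to sign, and hence the same axis.

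Each non-exceptional $x_j$ lies within $L/H$ of one of these axes. Each point of $\Sigma$ lies within $2L/H$ of some $x_j$. Together with \eqref{E:inradius}, this proves the theorem.
\end{proof}

\section{Area Estimate and Compactness Theorem}
In this section we prove Theorems \ref{T:area} and \ref{T:compactness}. We use Alexandrov's theorem \cite{Al} that an embedded CMC surface in an open hemisphere is a round sphere. It implies that every embedded CMC surface of positive genus has diameter at least $\pi/2$ in $\mb S^3$.

\subsection{Area Estimate}
\begin{proof}[Proof of Theorem \ref{T:area}]
Since $\Sigma$ is connected and has diameter at least $\pi/2$, there are at least $c(1+H)$ disjoint balls of radius $c/(1+H)$ centered on $\Sigma$. By the monotonicity formula, each contains area at least $c/(1+H)^2$. This gives the lower bound.

For the upper bound, first suppose $H\leq1$. We may assume $|\Sigma|\geq256\pi g$. By \eqref{E:defect}, the set $\Sigma'=\Sigma\setminus E_1$ has area at least $|\Sigma|/2$. On $\Sigma'$ we have $\mu\leq1+e\kappa$, and \eqref{E:GB} gives $\int_\Sigma\kappa^2\leq3|\Sigma|$. By Lemma \ref{L:volume} and the Cauchy-Schwarz inequality,
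\[\tfrac14|\Sigma|^2\leq|\Sigma'|^2\leq6\pi^2\int_{\Sigma'}(1+\mu)\leq C|\Sigma|.\]
So $|\Sigma|\leq Cg$ when $H\leq1$.

Now suppose $H\geq1$. By \eqref{E:GB},
\[\int_\Sigma\kappa\leq\sqrt2H|\Sigma|+\sqrt{4\pi g|\Sigma|}\leq C\Big(H|\Sigma|+\frac gH\Big).\]
Write $\mu=H+\kappa+(\mu-\lambda_1)$ and $V=\Vol(\Omega)$. Then \eqref{E:QPS} and Lemma \ref{L:volume} give
\[|\Sigma|^2\leq3V\int_\Sigma(1+\mu)\leq CV\Big(H|\Sigma|+\frac gH\Big).\]
Hence
\begin{equation}\label{E:areavolume}
|\Sigma|\leq C\Big(HV+\sqrt{gV/H}\Big).
\end{equation}
Theorem \ref{T:circles} gives $V\leq Cg/H^2$, and so $|\Sigma|\leq Cg/H$. This proves \eqref{E:main}.

In particular $|\Sigma|\leq C\sqrt g$ if $H\geq\sqrt g$. If $1\leq H\leq\sqrt g$, the same bound follows from \eqref{E:areavolume} with $V\leq2\pi^2$.
\end{proof}

\begin{remark}
The tube of mean curvature $H$ about a great circle has area $2\pi^2/\sqrt{1+H^2}$. For large $H$ one can choose $g$ disjoint such tubes about Hopf fibers, for any $g\leq cH^2$. So if disconnected surfaces of total genus $g$ are allowed, the order $g/H$ is attained. We do not know whether it is attained by connected surfaces.
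\end{remark}

\subsection{The Limit Network}
\begin{proof}[Proof of Theorem \ref{T:compactness}]
If $H_i$ has a bounded subsequence, Theorem \ref{T:area} gives the first alternative. So let $H_i\to\infty$. Then $|\Sigma_i|\to0$. After passing to a subsequence, $\Sigma_i$ converges to a compact connected set $\Gamma$ of diameter at least $\pi/2$. By \eqref{E:inradius}, $\overline\Omega_i$ converges to $\Gamma$ as well.

By Theorem \ref{T:circles}, $\Gamma$ is contained in the union of at most $\max\{1,3g-3\}$ great circles and a finite set. Since $\Gamma$ has no isolated points, it is contained in the circles. A connected closed subset of a finite graph is a finite union of arcs, so $\Gamma$ is a geodesic network.

Suppose it is not balanced at $p$. Then there is a unit vector $e\perp p$ having negative inner product with all outgoing directions. Near $p$ define the angle
\[\theta(x)=\arg\big(\langle x,p\rangle+\sqrt{-1}\,\langle x,e\rangle\big).\]
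Its level sets lie in great spheres, and $\partial_\theta$ is a Killing field. Choose $r<\pi/4$ so that $\theta<0$ on $\Gamma\cap\overline B_r(p)\setminus\{p\}$. Then choose $\delta<r/8$ so that $\theta<-3\delta$ on $\Gamma\cap\overline B_r(p)\setminus B_{r/4}(p)$. For large $i$, the set
\[\Omega_i'=\Omega_i\cap B_r(p)\cap\{\theta>-2\delta\}\]
lies in $B_{r/4}(p)$, and the supremum of $\theta$ on it tends to $0$.

We apply Alexandrov reflection to $\Omega_i'$ across the spheres $\{\theta=t\}$, with $t$ decreasing to $-\delta/2$. The reflected caps stay in $B_{r/2}(p)\cap\{\theta>-3\delta/2\}$. A first tangency with $\Sigma_i$, in the interior or at the boundary, would force a component of the cap and its reflection to form a closed surface in $\Sigma_i$. Then $\Sigma_i\subset B_r(p)$, which is impossible.

So there is no tangency, and the Jacobi field $\langle\partial_\theta,\nu\rangle$ does not vanish on $\Sigma_i\cap B_r(p)\cap\{\theta>-\delta/2\}$. This piece is therefore stable. On a stable surface in $\mb S^3$ with constant mean curvature $H>0$, every point is within intrinsic distance $C/H$ of the boundary; see \cite{Ma}. But the piece contains points converging to $p$, whose distance from its boundary is at least $c\delta$. This is a contradiction for large $i$.
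\end{proof}

\section{Examples with Unbounded Area}
In this section we prove Theorem \ref{T:example}. We perturb the Hopf flow so that one orbit sweeps slowly along a very long curve, and we put a tube around that orbit. The first idea is borrowed from Anosov-Katok \cite{AK}. The tube is found by a formal expansion as in \cite{MP,MMP}, except that we remove the obstructions by changing the metric.

Let $G_0$ be the round metric on $\mb S^3\subset\mb C^2$, let $\xi$ be the unit Hopf field, and let $\Pi:\mb S^3\to\mb S^2(1/2)$ be the Hopf submersion. Complex conjugation $\sigma$ is an isometry with $\sigma_*\xi=-\xi$, and it covers a reflection of $\mb S^2(1/2)$.

\begin{lemma}\label{L:tube}
Let $\mathcal D\subset\Pi(\{z_1\neq0\})$ be an open round disk invariant under this reflection. For all $k\in\mb N$ and $\delta>0$ there is a smooth metric $G$ such that:
\begin{enumerate}
\item $G-G_0$ has compact support in $\Pi^{-1}(\mathcal D)$, and $\|G-G_0\|_{C^k}<\delta$;
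\item $\Pi^{-1}(\mathcal D)$ contains an embedded CMC torus for $G$, with area and mean curvature larger than $k$.
\end{enumerate}
The torus is a tube about a $(q,q\pm1)$ torus knot, where $q$ can be any sufficiently large integer.
\end{lemma}

\begin{proof}
Choose a smooth simple closed curve in $\mathcal D$, invariant under the reflection, of length $\ell>k$. Parametrize it with constant speed by $s\in\mb R/2\pi\mb Z$, so that the reflection acts by $s\mapsto-s$. Let $T$ be its preimage under $\Pi$. Near $T$ we use coordinates $(t,s,r)$, where $t=\arg z_1$ and $(s,r)$ are pulled back from Fermi coordinates about the curve. Then $\xi=\partial_t$ and $\sigma(t,s,r)=(-t,-s,r)$. On $T$ put
\[Y_\eps=\partial_t+\frac{4\eps}\ell\,\partial_s.\]

\emph{Step 1: the mean curvature of the tubes.} Let $G=G_0+h$, with $h$ small and $\sigma$-invariant. Along $T$ let $n_1,n_2$ be the $G$-orthonormal frame of $Y_\eps^\perp$ with $n_1$ tangent to $T$, $ds(n_1)>0$ and $dr(n_2)>0$. Put $n(\theta)=n_1\cos\theta+n_2\sin\theta$. The map $\sigma$ acts on $T\times S^1$ by $(p,\theta)\mapsto(\sigma p,\pi-\theta)$. For a small invariant function $w$ on $T\times S^1$, consider
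\[\Psi(p,\theta)=\exp^G_p\big(\eps(1+w(p,\theta))\,n(\theta)\big).\]
When $p$ is restricted to an orbit of $Y_\eps$, this is an immersed tube. Let $H(p,\theta)$ be the mean curvature of that tube, and set
\[P(\eps,w,h)=2\eps H-1.\]
This is a $\sigma$-invariant function on $T\times S^1$.

In the frame $Y_\eps,\eps^{-1}\partial_\theta$, the first fundamental form is smooth and nondegenerate up to $\eps=0$, and $\eps$ times the second fundamental form is smooth. So, for $w$ and $h$ ranging in finite dimensional spaces, $P$ is smooth up to $\eps=0$:
\[P=P_0(w)+\eps P_1(w,h)+O(\eps^2).\]
Here $1+P_0(w)$ is the curvature of the plane curve with polar radius $1+w$. It does not depend on $h$, and the linearization of $P_0$ at $0$ is $-(\partial_\theta^2+1)$. By the usual formula for distance tubes, $P_1(0,h)=-G(\mathbf k_h,n(\theta))$, where $\mathbf k_h$ is the curvature vector of the Hopf fibers in the metric $G$. In particular $P(\eps,0,0)=O(\eps^2)$.

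We have $(\nabla_\xi\xi)^\flat=\mathcal L_\xi(\xi^\flat)-\frac12d|\xi|^2$ in any metric. So the linearization of $\mathbf k_h^\flat$ at $h=0$ is the following one-form on $\xi^\perp$:
\[\mathcal K(h)=\mathcal L_\xi\big(h(\xi,\cdot)\big)-\tfrac12d\big(h(\xi,\xi)\big).\]

\emph{Step 2: $\mathcal K$ is onto.} Let $f=f_1\,ds+f_2\,dr$ be a $\sigma$-invariant one-form along $T$, and let $\bar f_j(s)$ be the average of $f_j$ over $t$. By invariance $\bar f_1$ is odd, so it has a periodic primitive. Put
\[\phi=\int_0^s\bar f_1+r\bar f_2(s),\qquad\beta=b_1\,ds+b_2\,dr,\]
where the $b_j$ are periodic solutions of $\partial_tb_j=f_j-\bar f_j$. Then
\[h=\xi^\flat\otimes\beta+\beta\otimes\xi^\flat-2\phi\,G_0\]
satisfies $\mathcal K(h)=f$ along $T$. After cutting off in $r$ and averaging over $\sigma$, we may take $h$ invariant and compactly supported in $\Pi^{-1}(\mathcal D)$.

\emph{Step 3: approximate solutions.} Suppose $w=O(\eps^2)$ and $h=O(\eps)$ are invariant polynomials in $\eps$, and
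\[P=\eps^jQ+O(\eps^{j+1})\quad\text{for some }j\geq2.\]
By Step 1, adding $\eps^jw'$ to $w$ and $\eps^{j-1}h'$ to $h$ changes $P$ by
\[-\eps^j\big((\partial_\theta^2+1)w'+\mathcal K(h')(n(\theta))\big)+O(\eps^{j+1}).\]
By Step 2 we can choose an invariant $h'$ that cancels the $\cos\theta$ and $\sin\theta$ modes of $Q$. An invariant $w'$ then cancels the other modes. Starting from $w=h=0$, after finitely many steps we obtain $w_\eps=O(\eps^2)$ and $h_\eps=O(\eps)$ with
\begin{equation}\label{E:formal}
P(\eps,w_\eps,h_\eps)=O(\eps^{k+1})
\end{equation}
in every $C^l$ norm on $T\times S^1$.

\emph{Step 4: an exact solution.} Take $\eps=\ell/(4q)$ with $q$ a large integer. The orbits of $Y_\eps$ are then closed, of period $2\pi q$. Each runs $q$ times along the fiber and once along $s$, so it is a $(q,q\pm1)$ torus knot. Let $\Sigma$ be the tube over one orbit.

Neighbouring strands of the orbit differ by $2\pi/q$ in $s$, so their distance is asymptotically $\ell/q=4\eps$. After dilation by $1/\eps$ about any of its points, $\Sigma$ is therefore smoothly close on compact sets to a row of parallel unit cylinders whose axes are $4$ apart. So for large $q$ it is embedded. In the dilated metric it has uniformly bounded geometry and a tubular neighbourhood of width $1/2$. Its area tends to $(2\pi q)(2\pi\eps)=\pi^2\ell>k$.

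Let $d$ be the signed distance to $\Sigma$, positive inside. Extend $P$ from $\Sigma$ to be constant along normal geodesics, and put
\[u=\chi(d/\eps)\,\frac d{2\eps}\,P,\]
where $\chi$ is supported in $(-1/2,1/2)$ and equals $1$ near $0$. On $\Sigma$ we have $u=0$ and $\partial_\nu u=H-\frac1{2\eps}$. So in the metric $G=e^{2u}(G_0+h_\eps)$, the mean curvature of $\Sigma$ is
\[H-\partial_\nu u=\frac1{2\eps},\]
and its area is unchanged.

By \eqref{E:formal}, $u$ and its derivatives are $O(\eps^{k+1})$ in the dilated metric. Hence $\|u\|_{C^k}=O(\eps)$ in the original one. Thus $\|G-G_0\|_{C^k}\to0$ as $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
Choose disjoint invariant disks $\mathcal D_k$ for $k\geq k_0$. Apply Lemma \ref{L:tube} in $\mathcal D_k$ with $\delta=2^{-k}$, using increasing integers $q_k\geq3$ spaced at least $3$ apart. The perturbations have disjoint supports, and their sum converges in $C^\infty$. If $k_0$ is large, the resulting metric lies in the given neighbourhood of $G_0$. Each torus keeps its mean curvature and its area. The tori are tubes about distinct nontrivial torus knots, so they are pairwise non-isotopic.
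\end{proof}

\appendix
\section{Second Derivatives of the Two-Point Function}
In this appendix we prove Lemma \ref{L:PDE}. Both inequalities have the form $\dv(a\nabla\mu)\geq f$, with $a$ positive definite and locally Lipschitz on $U$. Since $\mu$ is semiconvex, it suffices to prove them at points $x\in U$ where $\mu$ is twice differentiable.

The function
\[Z(x,y)=\mu(x)(1-\langle x,y\rangle)-\langle y,\nu(x)\rangle\]
is nonnegative on $\Sigma\times\Sigma$. Choose $y\neq x$ with $Z(x,y)=0$, and put $s=1-\langle x,y\rangle$. Let $y^\top$ be the projection of $y$ to $T_x\Sigma$. The $x$-gradient of $Z$ is $s\nabla\mu-Wy^\top$, and it vanishes. So $y^\top=s\zeta$. Also $\langle y,\nu(x)\rangle=\mu s$, and $|y|=1$ gives
\begin{equation}\label{E:s}
2/s=1+\mu^2+|\zeta|^2.
\end{equation}

The reflection $R$ of $\mb R^4$ that exchanges $x$ and $y$ fixes the vector $\mu x+\nu(x)$, so it preserves the inscribed ball. Hence $R$ maps $T_x\Sigma$ to $T_y\Sigma$ and $\nu(x)$ to $\nu(y)$. For $b\in T_x\Sigma$ we have $Rb=b-\langle b,\zeta\rangle(y-x)$.

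Now differentiate again. We use the Codazzi equations and
\[\nabla_j\langle y,e_k\rangle=\mu sA_{jk}-(1-s)\delta_{jk}.\]
Identifying the two tangent planes by $R$, we get
\[Z_{xx}=s\big(M-W(I+\mu A)\big)+W,\qquad Z_{xy}=-W,\qquad Z_{yy}=\mu I-A(y),\]
where
\[M=\nabla^2\mu-\nabla\mu\otimes\zeta-\zeta\otimes\nabla\mu+\nabla_\zeta A.\]
Since $H$ is constant, $\tr Z_{yy}=2m=\tr W$. Since $Z$ has a minimum at $(x,y)$,
\begin{equation}\label{E:Hess}
Z_{xx}(a,a)-2W(a,b)+Z_{yy}(b,b)\geq0\quad\text{for all }a,b\in T_x\Sigma.
\end{equation}
Let $e_1,e_2$ be principal directions at $x$.

\begin{proof}[Proof of \eqref{E:first}]
Take $a=b=e_j$ in \eqref{E:Hess} and sum over $j$. This gives $\tr M\geq\tr(W(I+\mu A))$, that is,
\[\Delta\mu-2\langle\nabla\mu,\zeta\rangle\geq2m+\mu(2H\mu-|A|^2)=2Km+2HD.\]
Since $W\leq2mI$, we have $2\langle\nabla\mu,\zeta\rangle\geq|\nabla\mu|^2/m$. Dividing by $m$ gives \eqref{E:first}.
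\end{proof}

\begin{proof}[Proof of \eqref{E:second}]
Take $a=mW^{-1}e_j$ and $b=e_j$ in \eqref{E:Hess} and sum over $j$. This gives
\[s\big(\langle W^{-2},M\rangle-\tr(W^{-1}(I+\mu A))\big)\geq\frac2m-\tr W^{-1}=-\frac{2\kappa^2}{mD}.\]
Now use \eqref{E:s}, together with $I+\mu A=(1+\mu^2)I-\mu W$ and $\tr W^{-1}=2m/D$. We obtain
\begin{equation}\label{E:trace}
D\langle W^{-2},M\rangle\geq\frac{2D}m(1+H\mu)+\frac{\kappa^2}m(1+\mu^2)-\frac{\kappa^2}m|\zeta|^2.
\end{equation}

The left side is close to a divergence. Let $W^*=DW^{-1}=(\mu-2H)I+A$. By the Codazzi equations, $\dv W^*=\nabla\mu$. Differentiating $W\zeta=\nabla\mu$ gives
\[W\nabla_j\zeta=\nabla_j\nabla\mu-\mu_j\zeta+(\nabla_\zeta A)e_j.\]
Therefore
\[\dv(W^*\zeta)=D\langle W^{-2},M\rangle+(W+W^*)(\zeta,\zeta)=D\langle W^{-2},M\rangle+2m|\zeta|^2.\]
Since $X=W^*\zeta/m$ and $\langle W^*\zeta,\nabla m\rangle=D|\zeta|^2$, inequality \eqref{E:trace} yields
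\[\dv X\geq\frac{2D}{m^2}(1+H\mu)+\frac{\kappa^2(1+\mu^2)}{m^2}+\Big(2-\frac{\kappa^2+D}{m^2}\Big)|\zeta|^2.\]
Finally $\kappa^2+D=m^2$ and $\mu\geq\max\{H,m\}$, so this implies \eqref{E:second}.
\end{proof}

\end{document}
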